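\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\overline{\mathcal{C}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sxs}{S^2\times S^2}

\title{Almost flat connections, exotic disks and stabilization}
\author{Claude}
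\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 1$ we construct two topologically isotopic slice disks in the 4-ball, with diffeomorphic complements, which become smoothly isotopic relative to the boundary after $n$ external stabilizations and no fewer. The same holds in every compact connected 4-manifold with nonempty boundary. This includes the punctured $K3$, where Lin and Mukherjee found a pair of 22-component surfaces that survives one stabilization. We distinguish the double branched covers of the disks by a mod 2 count of connections with small curvature. The count is computed from an $SU(2)$-representation variety, and each stabilization of a cover multiplies it by the third Stiefel--Whitney class of the base point bundle.
\end{abstract}

\maketitle

\section{Introduction}

A moduli space of irreducible $SU(2)$-connections carries a real vector bundle of rank three, the base point bundle. Connected sum with $\sxs$ cuts an instanton moduli space down by the Euler class of this bundle. That class is torsion, so Donaldson's polynomials do not survive the operation. Its mod 2 reduction $w_3$, however, is not nilpotent in $H^*(BSO(3);\F)$. Torsion classes were used to study stabilization by Fintushel--Stern \cite{FS93}. More recently $w_3$ has led to Fr{\o}yshov's invariant $q_3$ \cite{Fro} and to the homology spheres of large surgery number found by Daemi--Liu--Miller Eismeier \cite{DLM}. In this paper we build moduli spaces that can be described explicitly and on which a prescribed power of $w_3$ is nonzero. This gives an obstruction to stable diffeomorphism (Theorem \ref{thm:obstruction}). We begin with its application to surfaces.

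\subsection{Exotic surfaces}
Two smooth surfaces with the same boundary in a 4-manifold $W$ form an \emph{exotic pair} if they are ambiently isotopic relative to $\partial W$ topologically but not smoothly. A \emph{stabilization} will always be an external one, that is, a connected sum of $W$ with $\sxs$ away from the surfaces. An exotic pair becomes smoothly isotopic after finitely many stabilizations if $W$ is simply connected \cite{Gal}, and in many other cases \cite{GOP}. For connected surfaces in an ordinary homology class with simply connected complements, one is enough \cite{AKMRS}.

Lin--Mukherjee \cite{LM} proved that one is not enough in general. Their surfaces are unions of 22 disks in the punctured $K3$ and have diffeomorphic complements. Using Kang's cork \cite{Kang}, Hayden--Kang--Mukherjee \cite{HKM} then found exotic spheres in a 4-manifold with boundary that survive one stabilization. Both arguments stop there. The family Bauer--Furuta invariant used in \cite{LM} vanishes after two stabilizations \cite{Qiu}, and the class used in \cite{Kang} has square zero. For diffeomorphisms, Kang--Park--Taniguchi \cite{KPT} have an example that survives two. There are also exotic disks that survive many internal stabilizations \cite{Guth,GHKP}, or sums with definite manifolds \cite{DMT}, but these are different operations.

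We show that every positive integer occurs as the exact number of stabilizations needed. The surfaces are single disks, and the ambient manifold can be prescribed.

\begin{theorem}\label{thm:main}
Let $W$ be any compact connected smooth 4-manifold with nonempty boundary, for example $B^4$ or the punctured $K3$, and let $n\geq1$. There is a knot in $\partial W$ bounding smooth properly embedded disks $D_1,D_2\subset W$ with the following properties.
\begin{enumerate}
\item $D_1$ and $D_2$ are topologically isotopic relative to the boundary.
\item They are smoothly isotopic relative to the boundary after $n$ stabilizations, but not after $n-1$.
\item A self-diffeomorphism of $W$ takes $D_1$ to $D_2$. In particular, their complements are diffeomorphic.
\end{enumerate}
\end{theorem}

\begin{remark}
After $n-1$ stabilizations the disks are not even related by a diffeomorphism that fixes the boundary. Thus the diffeomorphism in (3) must move the boundary, unlike the Dehn twist that relates the surfaces of \cite{LM}.
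\end{remark}

Here is an outline of the proof. We obtain two disks by exchanging dots and zeros in a Kirby diagram, as in the work of Akbulut \cite{Akb} and Hayden \cite{Hay}. Both complements have fundamental group $\Z$, so the disks are topologically isotopic by a theorem of Conway--Powell \cite{CP}. The diagram is designed so that the double branched covers satisfy the hypotheses of Theorem \ref{thm:obstruction}, which gives an arbitrarily large lower bound. Erasing one circle of the diagram lowers the number of stabilizations by at most one, so every smaller value is attained as well. Finally we take the boundary sum of the two disks in both orders.

The argument needs a fixed boundary, and we do not settle the closed case.

\begin{question}
Is there an exotic pair of closed surfaces in a closed simply connected 4-manifold that survives one stabilization, or any given number?
\end{question}

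\subsection{The obstruction theorem}
Let $G=SU(2)$ be the group of unit quaternions and let $\g$ be its Lie algebra, both with the quaternion norm. Let $V$ be an oriented 4-manifold built from one 0-handle and finitely many 1- and 2-handles, and let $V'$ be a compact connected oriented 4-manifold with $\partial V'=\partial V$. Given a framed link $\gamma_1\cup\dots\cup\gamma_r\subset\partial V$, lower every framing by $2p$ and attach 2-handles to $V$ and to $V'$. Call the results $X_p$ and $X'_p$. They have the same boundary.

If $\cC\subset\Hom(\pi_1V,G)$ is a conjugation invariant set of irreducible representations, we write
\[
\bC=\cC/SO(3),\qquad E=\cC\times_{SO(3)}\g\longrightarrow\bC .
\]

\begin{theorem}\label{thm:obstruction}
There is a constant $t>0$, depending only on $r$, with the following property. Let $\cC$ be an open and closed subset of $\Hom(\pi_1V,G)$ such that for every $\rho\in\cC$:
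\begin{enumerate}
\item[(a)] $\rho$ is irreducible and $H^2(V;\ad\rho)=0$;
\item[(b)] $|\rho(\gamma_i)-1|\leq t$ for all $i$;
\item[(c)] the restriction of $\rho$ to $\pi_1(\partial V)$ does not extend over $\pi_1V'$.
\end{enumerate}
Then the following holds for all sufficiently large $p$. If $M$ and $M'$ are closed connected oriented 4-manifolds, $M$ is simply connected, and
\[
w_3(E)^{b^+(M)}\neq0\quad\text{in }H^*(\bC;\F),
\]
then no diffeomorphism $X_p\#M\to X'_p\#M'$ is the identity on the boundary.
\end{theorem}

The new handles may kill $\pi_1V$, and in our application they do. However, a flat connection extends over a very negatively framed handle with very little curvature, so $\cC$ persists as a family of almost flat connections. We count these on a closed manifold containing $X_p$. The use of small energy to obtain compactness goes back to Fintushel--Stern \cite{FS85}, and perturbations defined by parallel transport go back to Donaldson \cite{Don}. No Floer homology or gluing theorem is needed.

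\medskip
\textbf{Organization of the paper:} Section \ref{sec:invariant} defines the invariant behind Theorem \ref{thm:obstruction}. Section \ref{sec:disks} deduces Theorem \ref{thm:main} from Theorem \ref{thm:obstruction} and an algebraic statement, Proposition \ref{prop:words}. That proposition is proved in Section \ref{sec:words}. In Section \ref{sec:properties} we compute the invariant and prove Theorem \ref{thm:obstruction}.

\section{An Invariant from Almost Flat Connections}\label{sec:invariant}

In this section $V,V',\gamma_i$ and $\cC$ are as in Theorem \ref{thm:obstruction}. The constant $t$ is chosen in Proposition \ref{prop:apriori}.

\subsection{The necks}
Let $\Delta$ be the disk with polar coordinates $(s,\theta)$, $0\leq s\leq p+2$, and metric $ds^2+g(s)^2d\theta^2$. Here $g\leq1$ is a fixed smooth function, positive for $s>0$, equal to $s$ near $0$ and to $1$ for $s\geq1$. Let $S^2$ be the unit sphere, with north pole $o$. Give $Q=\Delta\times S^2$ the product metric and orientation.

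Define $\psi:\Delta\to S^2$ as follows. On each annulus $j\leq s\leq j+1$ with $1\leq j\leq p$, it is a translate of one fixed degree one map that equals $o$ near the boundary of the annulus. Elsewhere $\psi=o$. Put
\[
Q^\pm=\{(z,w)\in Q:\ \pm w\cdot\psi(z)\geq0\}.
\]
Then $Q^\pm$ is a 2-handle. Its core is the graph of $\pm\psi$, which has self-intersection $\pm2p$ relative to the product framing on the boundary.

In $V\cup-V$, choose tubular neighborhoods $S^1\times B^3$ of the $\gamma_i$ that meet $\partial V$ in $S^1\times B^2$ according to the given framings, with their upper halves in $-V$. Replace them by copies $Q_1,\dots,Q_r$ of $Q$, orienting the $\gamma_i$ so that the orientations match. The result is
\[
X_p\cup U,\qquad U=V^-\cup Q_1^+\cup\dots\cup Q_r^+,
\]
where $V^-\cong-V$ is what remains of $-V$. The same construction applied to $V'\cup-V$ gives $X'_p\cup U$, with the same $U$.

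We call the $Q_i$ the \emph{necks} and their complement the \emph{fixed part}. Give the fixed part a metric, independent of $p$, that continues each neck by the product $[p+2,p+3]\times S^1\times S^2$, with $V^-$ occupying the northern half. We use the same metric on $V^-$ in both cases.

A \emph{closure} of $U$ is a closed connected oriented 4-manifold $N\supset U$. A metric on $N$ is \emph{admissible} if it restricts to the given metric on $U$. The closures of interest are $(X_p\#M)\cup U$ and $(X'_p\#M')\cup U$, where the sum is taken in a fixed small ball away from the extended necks. A metric on one of these is \emph{standard} if it is the metric just described outside that ball.

Fix based loops in the interior of $V^-$ that generate $\pi_1V$. If there are $l$ of them, they embed $\Hom(\pi_1V,G)$ in $G^l$, and they assign to a connection $A$ its holonomy $\hol(A)\in G^l$. By (a), $\cC$ is a compact submanifold on which $SO(3)$ acts freely. The tangent spaces of $\bC$ are the groups $H^1(V;\ad\rho)$, so $\dim\bC=-3\chi(V)$. Fix a closed invariant tubular neighborhood $\cT\subset G^l$ of $\cC$ containing no other representations, and an equivariant retraction $\cT\to\cC$.

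\subsection{The equation}
A \emph{configuration} on a closure $N$ is a pair $(A,\eta)$. Here $A$ is a $W^{1,6}$ connection on the trivial $G$-bundle, and $\eta=(\eta_1,\dots,\eta_r)$, with $\eta_i$ in the fiber of the adjoint bundle at $(0,o)\in Q_i$. Gauge transformations of class $W^{2,6}$ act on both entries. Recall that $W^{1,6}$ embeds compactly in $C^0$.

We spread $\eta_i$ over $Q_i$ by parallel transport. Fix a smooth unit section $e$ of $\psi^*TS^2$. Consider two paths from $(0,o)$ to $(z,w)$. Both begin by running radially in the graph of $\psi$ to $(z,\psi(z))$, and then stay in the fiber $\{z\}\times S^2$. The first follows the minimal geodesic to $w$. The second follows the half great circle in the direction $e(z)$ to $-\psi(z)$, and then the minimal geodesic to $w$. Let $T_1,T_2$ denote parallel transport along these paths, and set
\[
\phi_i(z,w)=\chi\,T_1\eta_i+(1-\chi)\,T_2\eta_i .
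\]
Here $\chi\in[0,1]$ is a fixed smooth function of $w\cdot\psi(z)$, equal to $1$ on $[0,1]$ and to $0$ near $-1$. Thus $|\phi_i|\leq|\eta_i|$, with equality on $Q_i^+$. The section $\phi_i\in C^0$ is gauge equivariant and depends smoothly on $\eta_i$ and on $A\in C^0$.

We use two closed 2-forms on $Q$. Fix a smooth probability density on $SO(3)$, supported on rotations $R$ such that $w\cdot Rw\geq1/2$ for all $w\in S^2$. Define $\Omega$ by requiring that $\int_Q\alpha\wedge\Omega$ be the average over $R$ of the integral of $\alpha$ over the graph of $R\psi$. The form $\Omega$ is smooth, closed, bounded independently of $p$, and supported where $w\cdot\psi(z)\geq1/2$. It is dual to the graph of $\psi$ and is pulled back from $S^2$ near $\partial Q$. Hence
\begin{equation}\label{eq:square}
\|\Omega^+\|^2-\|\Omega^-\|^2=\int_Q\Omega\wedge\Omega=2p .
\end{equation}
Unlabelled norms are $L^2$ norms. The second form, $\beta$, is the area form of $\Delta$ multiplied by a cutoff function of $s$ that equals $1$ for $s\leq p+1$ and vanishes near $\partial\Delta$. We put $\mu=\int_\Delta\beta$, so $2\pi p\leq\mu\leq6\pi p$.

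The equation is
\begin{equation}\label{eq:main}
F_A^+=\sum_{i=1}^r\phi_i\,\omega ,
\end{equation}
where the $i$th term is extended by zero outside $Q_i$. We consider it in two cases.
\begin{enumerate}
\item[(I)] $N$ is any closure with an admissible metric, and $\omega=\Omega^+$.
\item[(II)] $N=(X_p\#M)\cup U$ has a standard metric, and $\omega=(1-\lambda)\Omega^++\lambda\beta^+$ for some $\lambda\in[0,1]$.
\end{enumerate}
Case (I) defines the invariant, and case (II) is used to compute it.

\subsection{Estimates}
For an open set $Z$, put $\varepsilon_Z(A)=\|F_A\|_{L^2(Z)}+\|F_A^+\|_{L^6(Z)}$.

\begin{lemma}\label{lem:holonomy}
Let $Z$ be an oriented Riemannian 4-manifold, let $K\subset Z$ be compact, and let $L>0$. There is a constant $C$ such that the holonomy $h$ of any connection $A$ around the boundary of any $L$-Lipschitz map $[0,1]^2\to K$ satisfies $|h-1|\leq C\varepsilon_Z(A)$.
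\end{lemma}

\begin{proof}
Let $B$ be a small ball on which $\|F_A\|_{L^2}$ is below a universal threshold. Uhlenbeck's theorem \cite{Uhl} gives a gauge in which the connection form satisfies $d^*a=0$ and $\|a\|_{W^{1,2}}\leq C\|F_A\|_{L^2(B)}$. We have $d^+a=F_A^+-(a\wedge a)^+$. Apply the $W^{1,3}$ elliptic estimate to $fa$, where $f$ is a cutoff function. The quadratic term is bounded by $C\|a\|_{L^4}\|fa\|_{L^{12}}$ and can be absorbed, since $W^{1,3}\subset L^{12}$. So $\|a\|_{L^{12}}\leq C\varepsilon_B$ on a smaller ball. The $W^{1,6}$ estimate on a still smaller ball $B'$ gives
\begin{equation}\label{eq:local}
\|a\|_{C^0(B')}\leq C\|a\|_{W^{1,6}(B')}\leq C'(\varepsilon_B+\varepsilon_B^2).
\end{equation}
Since $|h-1|\leq2$, we may assume that $\varepsilon_Z(A)$ is small. Cover $K$ by finitely many balls $B'$, and cut the square into a bounded number of squares, each mapping into one of them. Then $h$ is a product of conjugates of the holonomies around the small squares, and \eqref{eq:local} bounds each of these.
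\end{proof}

We also need the following form of Stokes' theorem. Take a smooth connection on a disk, with boundary holonomy $h$, and let $\widehat F$ be its curvature transported to the center along radii. Then the holonomy around any sector is within $\int|F|$ of $1$, and
\begin{equation}\label{eq:stokes}
\Big|\int\widehat F\Big|\leq|h-1|+\Big(\int|F|\Big)^2 .
\end{equation}
Indeed, in radial gauge the boundary value $a(\theta)\,d\theta$ satisfies $\int a\,d\theta=\int\widehat F$ and $\int|a|\,d\theta\leq\int|F|$. The sector holonomy solves $h'=-ah=-a-a(h-1)$, and both claims follow by integration.

\begin{lemma}\label{lem:fiber}
For a smooth configuration and any fiber $S=\{z\}\times S^2$ of $Q_i$,
\[
\Big|\int_S\langle\phi_i,F_A\rangle\Big|\leq12\pi|\eta_i|\int_S\big|F_A|_S\big|^2 .
\]
\end{lemma}

\begin{proof}
View $S$ as a disk centered at $\psi(z)$ with its boundary collapsed, so that $h=1$ in \eqref{eq:stokes}. The two paths defining $\phi_i$ differ by the boundary of a sector. Hence $|\phi_i-T_1\eta_i|\leq2|\eta_i|\int_S\big|F_A|_S\big|$. The left side is therefore at most $3|\eta_i|(\int_S\big|F_A|_S\big|)^2$. Now apply the Cauchy--Schwarz inequality.
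\end{proof}

The next estimate is the only place where the sign of the framings matters.

\begin{proposition}\label{prop:apriori}
There are constants $0<\tau\leq1/10$ and $0<t\leq\tau/\sqrt r$, depending only on $r$, such that the following holds for large $p$, uniformly in cases {\rm(I)} and {\rm(II)}. If a solution of \eqref{eq:main} has $\hol(A)\in\cT$ and $p|\eta|\leq\tau$, then $\hol(A)\in\operatorname{int}\cT$ and $p|\eta|\leq\tau/2$.
\end{proposition}

\begin{proof}
In this proof the constants $C$ depend only on $r$ and the fixed choices used to build $Q$. In particular they do not depend on $V$, $N$, $p$, $t$ or $\tau$. Write $F=F_A$. The bundle is trivial, so $\|F^-\|=\|F^+\|$. Thus \eqref{eq:main} gives
\begin{equation}\label{eq:energy}
\|F^+\|_{L^\infty}\leq C\tau/p,\qquad\|F\|\leq C\tau/\sqrt p .
\end{equation}
We will average over a family of maps $f:\Delta\to S^2$. In case (I) these are the maps $R\psi$, and the average of their graphs is $\Theta=\Omega$. In case (II) they are the constant maps, and the average is $\Theta=\mathrm{vol}_{S^2}/4\pi$.

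\emph{Step 1: the fixed part.} The relators of a finite presentation of $\pi_1V$ bound disks in the interior of $V^-$. By Lemma \ref{lem:holonomy} and \eqref{eq:energy}, $\hol(A)$ satisfies the relations up to an error that tends to zero as $p\to\infty$. Since $\cT$ is compact, the distance from $\hol(A)$ to $\cC$ tends to zero. In particular $\hol(A)\in\operatorname{int}\cT$ for large $p$.

Let $h_f$ be the holonomy around the boundary of the graph of $f$ in $Q_i$. This loop is freely homotopic to a fixed word representing $\gamma_i$. The homotopy can be taken uniformly Lipschitz, in a region whose geometry is independent of $p$, and inside $\operatorname{int}U$ in case (I). So (b) and Lemma \ref{lem:holonomy} give $|h_f-1|\leq2t$ for large $p$.

\emph{Step 2: transport along a neck.} Define a section $\phi_f$ over the graph of $f$ by transporting $\eta_i$ along a minimal geodesic to $(0,f(0))$, and then radially in that graph. We claim that
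\begin{equation}\label{eq:transport}
|\phi_i-\phi_f|\leq C\tau|\eta_i| .
\end{equation}
The paths being compared lie over the same ray of $\Delta$. Join them by a minimal geodesic in the fiber over each integer value of $s$. This writes the loop that they form as a product of conjugates of loops of bounded length, at most one over each interval $[j,j+1]$ of the ray.

Each of these loops bounds a uniformly Lipschitz disk. In case (I), use the strip ruled by minimal geodesics, which lies in $\{w\cdot\psi\geq1/2\}$. In case (II), use that $[j,j+1]\times S^2$ is compact and simply connected. Let $Z_j$ be the region $j-1<s<j+2$, intersected with $\operatorname{int}U$ in case (I). Only finitely many isometry types occur, independently of $p$. By Lemma \ref{lem:holonomy}, the holonomy of the whole loop differs from $1$ by at most
\[
C\sum_{j=0}^{p+1}\varepsilon_{Z_j}(A)\leq C\big(\sqrt p\,\|F\|+p\|F^+\|_{L^\infty}\big)\leq C\tau .
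\]
This proves \eqref{eq:transport}.

\emph{Step 3: the flux.} The maps $f$ have uniformly bounded derivative, and for each $z$ the distribution of $f(z)$ has uniformly bounded density. So the average of $(\int_{\operatorname{graph}f}|F|)^2$ is at most $Cp\|F\|^2$. For any smooth configuration, applying \eqref{eq:stokes} to each graph and averaging gives
\[
\Big|\int_{Q_i}\langle\phi_i,F\rangle\wedge\Theta\Big|
\leq|\eta_i|\big(\sup_f|h_f-1|+Cp\|F\|^2\big)+C\sqrt p\,\|F\|\sup_f\|\phi_i-\phi_f\|_{C^0}.
\]
By continuity this holds for all configurations. For our solution it yields
\begin{equation}\label{eq:flux}
\Big|\int_{Q_i}\langle\phi_i,F\rangle\wedge\Theta\Big|\leq C|\eta_i|(t+\tau^2).
\end{equation}

\emph{Step 4: the bound on $\eta$.} In case (I) we have $|\phi_i|=|\eta_i|$ on the support of $\Omega$, so $\|F^-\|=\|F^+\|=|\eta|\,\|\Omega^+\|$. Using \eqref{eq:square},
\[
\sum_i\int_{Q_i}\langle\phi_i,F\rangle\wedge\Omega
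\geq|\eta|^2\|\Omega^+\|\big(\|\Omega^+\|-\|\Omega^-\|\big)\geq p|\eta|^2 .
\]
In case (II) we use the self-dual form $\varpi=\mathrm{vol}_\Delta+\mathrm{vol}_{S^2}$. Both $\int_Q\Omega\wedge\varpi=\operatorname{area}(\Delta)+4\pi p$ and $\int_Q\beta\wedge\varpi=4\pi\mu$ are at least $4\pi p$. By \eqref{eq:transport}, $|\phi_i|^2$ is within $C\tau|\eta_i|^2$ of $|\eta_i|^2$. So for small $\tau$,
\[
\int_{Q_i}\langle\phi_i,F\rangle\wedge\varpi=\int_{Q_i}|\phi_i|^2\,\omega\wedge\varpi\geq(4\pi-C\tau)p|\eta_i|^2\geq p|\eta_i|^2 .
\]
On the left, the $\mathrm{vol}_{S^2}$ term is bounded by \eqref{eq:flux}. The $\mathrm{vol}_\Delta$ term is at most $C|\eta_i|\tau^2$ by Lemma \ref{lem:fiber} and \eqref{eq:energy}.

In both cases we obtain $p|\eta|\leq C(t+\tau^2)$. Choose $\tau$ small enough that $C\tau\leq1/4$, and then $t$ small enough that $Ct\leq\tau/4$.
\end{proof}

\subsection{Definition of the invariant}
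From now on $p$ is large. Let $\cB$ be the Banach manifold of gauge equivalence classes of configurations with $\hol(A)\in\operatorname{int}\cT$ and $p|\eta|<\tau$. All of these connections are irreducible. Holonomy followed by the retraction gives a smooth map
\[
\Phi:\cB\to\bC .
\]
The difference of the two sides of \eqref{eq:main} is a smooth section of a bundle over $\cB$ with fiber $L^6(\Lambda^+\otimes\g)$. The derivative of the right side is compact, because it factors through $C^0$. So the section is Fredholm. By the usual formula \cite{DK}, its index is
\begin{equation}\label{eq:index}
3r-\tfrac32\big(\chi(N)+\sigma(N)\big).
\end{equation}

\begin{lemma}\label{lem:compact}
The zero set $\cZ\subset\cB$ is compact. So is the total zero set over a path of admissible metrics in case {\rm(I)}, or over $\lambda\in[0,1]$ in case {\rm(II)}.
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, the total energy is below the universal threshold used for \eqref{eq:local}. Applying \eqref{eq:local} on a finite cover of $N$ by small balls bounds $F_A$ in $L^6$. By Uhlenbeck compactness, after gauge transformations any sequence of solutions has a subsequence converging weakly in $W^{1,6}$, and hence uniformly. We may put it in Coulomb gauge relative to its limit \cite{Weh}. The right side of \eqref{eq:main} and the quadratic term of the curvature then converge in $L^6$, so the elliptic estimate gives convergence in $W^{1,6}$. The limit lies in $\cB$ by Proposition \ref{prop:apriori}. The argument is the same if the metric or $\lambda$ varies in a compact family.
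\end{proof}

A Fredholm section with compact zero set has a localized Euler class in $H_*(\cB;\F)$, in degree equal to the index. See \cite[\S2]{Bru}; no orientation is needed mod 2. The class vanishes if $\cZ$ is empty, and it is invariant under homotopies with compact total zero set. If $\cZ$ is a submanifold whose tangent spaces are the kernels of the linearization, the class is the cap product of $[\cZ]$ with the top Stiefel--Whitney class of the cokernel bundle.

\begin{definition}
For a closure $N$ of $U$, let $I(N)\in H_*(\bC;\F)$ be the image under $\Phi_*$ of the localized Euler class in case (I).
\end{definition}

The admissible metrics form a convex set. By Lemma \ref{lem:compact}, $I(N)$ therefore depends only on $N$ up to diffeomorphisms that are the identity on $U$.

\section{Exotic Disks and Stabilization}\label{sec:disks}

We now prove Theorem \ref{thm:main}, assuming Theorem \ref{thm:obstruction} and the following proposition. Consider the free group on $x_1,\dots,x_{2k},y_1,\dots,y_{2k}$. Let $\iota$ be the involution that exchanges the indices $j$ and $k+j$, for $1\leq j\leq k$.

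\begin{proposition}\label{prop:words}
For every $k\geq4$ and $t>0$ there are words $\mathsf w_1,\dots,\mathsf w_k$ with the following properties.
\begin{enumerate}
\item Each word becomes trivial if we set all $x_a=1$. It also becomes trivial if we set $y_{k+j}=y_j$ for all $j$.
\item Put $R_j=x_j\mathsf w_j$ and $R_{k+j}=\iota(R_j)$, and let $R:G^{4k}\to G^{2k}$ be the resulting map. There is an open and closed subset $\cC\subset R^{-1}(1)$ along which $R$ is a submersion. Every point of $\cC$ is irreducible, has some $x_a\neq1$, and has $|y_a-1|\leq t$ for all $a$.
\item On $\bC$ we have $w_3(E)^b\neq0$ whenever $0\leq 3b\leq k-3$.
\end{enumerate}
\end{proposition}

\subsection{The disks}\label{subsec:construction}
Fix such words, and fix $p\geq1$. Substitute
\begin{equation}\label{eq:substitute}
x_{k+j}=zx_jz^{-1},\qquad y_{k+j}=zy_jz^{-1}.
\end{equation}
Then $R_1,\dots,R_k$ are words in $x_1,\dots,x_k,y_1,\dots,y_k,z$. By (1), $R_j$ becomes $1$ if the $x$'s are erased. It becomes $x_j$ if either the $y$'s or $z$ are erased.

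In the plane, place points $a_1,\dots,a_k,c_1,\dots,c_k,K$ at height $1$, and place $b_j$ at height $-1$ directly below $a_j$. The fundamental group of the punctured upper half-plane, based along the horizontal axis, is free on the vertical lassos $x_j,y_j,z$ around $a_j,c_j,K$. Form the pure braid in which each $b_j$ in turn moves up to the axis, travels along $R_j$, and returns. Its closure is a link $\mathbf a\cup\mathbf b\cup\mathbf c\cup K$, whose components we name after the points. Deleting strands erases the corresponding letters. Hence:
\begin{enumerate}
\item[(L1)] Both $\mathbf a\cup\mathbf c\cup K$ and $\mathbf b\cup\mathbf c\cup K$ are unlinks. In the complement of the first, $b_j$ represents $R_j$.
\item[(L2)] Each of $\mathbf a\cup\mathbf b\cup\mathbf c$ and $\mathbf a\cup\mathbf b\cup K$ is the split union of the Hopf links $a_j\cup b_j$ and an unlink.
\end{enumerate}

For $J\subset\{1,\dots,k\}$, define a 4-manifold $Z_J$ by the following Kirby diagram \cite{GS}. Put dots on $\mathbf a$ and on the $c_j$ with $j\in J$, and erase the other $c_j$. Attach 0-framed 2-handles along $\mathbf b$. For each $j\in J$, attach a $(-2p)$-framed 2-handle along a small meridian $m_j$ of $c_j$.

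By (L1), the dotted circles and $K$ bound a system of disjoint boundary-parallel disks in the 0-handle. Such a system is unique up to isotopy relative to the boundary. The disk bounded by $K$ gives a disk $D_J\subset Z_J$. Write $P_J=(Z_J,D_J)$. Exchanging the roles of $\mathbf a$ and $\mathbf b$ gives a second pair $P'_J=(Z'_J,D'_J)$ with the same boundary.

\begin{lemma}\label{lem:ball}
Both $Z_J$ and $Z'_J$ are diffeomorphic to $B^4$, and both disk complements have fundamental group $\Z$.
\end{lemma}

\begin{proof}
If we ignore $K$, then by (L2) either diagram is a split union of cancelling pairs. The disk exterior is obtained by putting a dot on $K$. The handle on $m_j$ has the same effect on its fundamental group as erasing $c_j$. By (L2), what remains is a split union of cancelling pairs and the dotted circle $K$.
\end{proof}

By a \emph{disk pair} we mean an oriented 4-ball with an oriented smooth properly embedded disk. Fix $W$. For disk pairs $P,P'$ with the same boundary, let $d(P,P')$ be the least $n$ for which there is a diffeomorphism of pairs
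\[
(W\natural P)\#n(\sxs)\longrightarrow(W\natural P')\#n(\sxs)
\]
that is the identity on the boundary. Put $d=\infty$ if there is no such $n$. Here $W$ is attached along a small 3-ball disjoint from the knot. The positions of this ball and of the stabilizations do not matter, since the complements of the knot and of the disks are connected. A diffeomorphism for $n$ gives one for every larger $n$.

By Cerf's theorem \cite{Cerf}, the identification of the boundaries extends to a diffeomorphism of the two 4-balls. So we can regard both disks as lying in $W\natural B^4\cong W$.

\begin{lemma}\label{lem:isotopy}
The two disks are smoothly isotopic relative to the boundary in $W\#n(\sxs)$ if and only if $n\geq d(P,P')$.
\end{lemma}

\begin{proof}
One direction is clear. For the other, let $f$ be a diffeomorphism that fixes the boundary and takes the first disk to the second. The summand $B^4$, and with it the first disk, lies in a collar of the boundary. By uniqueness of collars, $f$ is isotopic relative to the boundary to a diffeomorphism $f_1$ that is the identity on this collar. Then $ff_1^{-1}$ is isotopic to the identity relative to the boundary, and it takes the first disk to the second.
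\end{proof}

\subsection{Disks that survive many stabilizations}

\begin{proposition}\label{prop:lower}
Given $W$ and $n$, one can choose $k$, the words, and $p$ so that $d(P_J,P'_J)>n$ for $J=\{1,\dots,k\}$.
\end{proposition}

\begin{proof}
We drop the subscript $J$. First we identify the double branched covers.

Let $V$ and $V'$ be the double covers, branched along $D$ and $D'$, of the manifolds obtained by omitting the handles on the $m_j$. We use the covers given by linking number with $K$. By (L1), every circle of the diagram has linking number zero with $K$, so every 1- or 2-handle lifts to two handles and $\partial V=\partial V'$. The 0-handle lifts to a 4-ball. The 1-handles of $V$ give the generators $x_1,\dots,x_{2k},y_1,\dots,y_{2k}$ as in \eqref{eq:substitute}, and its 2-handles give the relators $R_1,\dots,R_{2k}$. The 0-framed meridians $m_j$ lift to a framed link with $r=2k$ components, which represent $y_1,\dots,y_{2k}$.

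Thus the double branched covers of $P$ and $P'$ are the manifolds $X_p$ and $X'_p$ of Theorem \ref{thm:obstruction}. By Lemma \ref{lem:ball} they are simply connected, with Euler characteristic $1$.

Suppose that $d(P,P')\leq n$. We claim that there is a diffeomorphism
\begin{equation}\label{eq:covers}
X_p\#M\cong X'_p\#M'
\end{equation}
relative to the boundary, where $M,M'$ are closed, connected and oriented, $M$ is simply connected, and $b_2(M)$ is a number $b_0$ depending only on $W$ and $n$.

Glue a second copy of $W$ to the first along the complement in $\partial W$ of the attaching 3-ball. We obtain a diffeomorphism $P\#M_0\to P'\#M_0$ relative to the boundary, where $M_0$ is the double of $W$ stabilized $n$ times. Take the double branched cover of the source that is trivial over the summand $M_0$. This is $X_p\#M_1$, with $M_1=M_0\#M_0$. The corresponding cover of the target contains $X'_p$ minus two balls, as the preimage of the punctured $Z'$. So it has the form $X'_p\#M'_1$. After an isotopy that makes our diffeomorphism a bundle isometry near $D$, it lifts to a diffeomorphism of these covers. One of the two lifts is the identity on the boundary.

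If $M_1$ is orientable, put $M_2=M_1$. Otherwise, pass to the orientation covers and fill the second boundary component with $X_p$ on both sides. This replaces $M_1$ by the connected sum $M_2$ of its orientation cover and a homotopy sphere. In either case we have $X_p\#M_2\cong X'_p\#M'_2$ relative to the boundary, with everything oriented. Moreover $\pi_1M_2$ and $\chi(M_2)$ depend only on $W$ and $n$.

Now do surgery on loops in $M_2$ representing a fixed set of $g$ generators of $\pi_1M_2$, and on their images. The images can be isotoped into the summand $M'_2$, since $X'_p$ is simply connected. This gives \eqref{eq:covers}, with $b_0=\chi(M_2)+2g-2$.

We now make the choices. Let $k=3b_0+4$, let $t$ be the constant of Theorem \ref{thm:obstruction} for $r=2k$, and take the words from Proposition \ref{prop:words}. The group $H^2(V;\ad\rho)$ is the cokernel of the derivative of $R$ at $\rho$, so (a) holds. Condition (b) is part of the proposition. Each $x_a$ is represented by a meridian of a lift of a component of $\mathbf a$. In $V'$ this meridian bounds the cocore of a 2-handle. Since some $\rho(x_a)\neq1$, condition (c) holds. Finally $w_3(E)^{b^+(M)}\neq0$, because $b^+(M)\leq b_0$. For large $p$, Theorem \ref{thm:obstruction} rules out \eqref{eq:covers}.
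\end{proof}

\subsection{The exact number of stabilizations}
The next lemma adapts the handle argument of \cite[\S3]{HKM}.

\begin{lemma}\label{lem:step}
We have $d(P_\emptyset,P'_\emptyset)=0$. For $j\notin J$,
\[
d(P_{J\cup\{j\}},P'_{J\cup\{j\}})\leq d(P_J,P'_J)+1 .
\]
\end{lemma}

\begin{proof}
By (L2), $K$ bounds a disk in the complement of $\mathbf a\cup\mathbf b$. Both $D_\emptyset$ and $D'_\emptyset$ are obtained by pushing this disk in from the common boundary. This proves the first claim.

In the diagram of $P_{J\cup\{j\}}$, change the dot on $c_j$ to a zero. This is surgery on a circle in the disk complement that is homotopic to $m_j$, and hence null-homotopic. So it is a connected sum with an $S^2$-bundle over $S^2$. The new intersection form is $\left(\begin{smallmatrix}0&1\\1&-2p\end{smallmatrix}\right)$, which is even, so the bundle is $\sxs$. On the other hand, the new diagram describes $P_J$ with 2-handles attached along $c_j$ and $m_j$.

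The same holds for the primed pairs, with the same framed link in $\partial Z_J=\partial Z'_J$. A diffeomorphism realizing $d(P_J,P'_J)$ extends by the identity over these two handles.
\end{proof}

The last lemma allows us to cancel summands from a boundary sum.

\begin{lemma}\label{lem:unknot}
Both $P_J\cup-P_J$ and $P'_J\cup-P_J$ are diffeomorphic to $S^4$ with an unknotted 2-sphere.
\end{lemma}

\begin{proof}
The first pair is the boundary of $P_J\times[0,1]$. This product is obtained from the standard pair $(B^5,B^3)$ by attaching 1- and 2-handles away from $B^3$. The attaching circles of the 2-handles lie in a 4-manifold, the complement of $\partial B^3$, whose fundamental group is free on the $x_j$, the $y_j$ with $j\in J$, and $z$. Homotopic links in a 4-manifold are isotopic. So the handles on the $m_j$ cancel the 1-handles $y_j$. After that $b_j$ represents $x_j$, and the remaining handles cancel. The standard pair is left.

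For the second pair, draw the link in the equator of $S^4$. Use one hemisphere as the 0-handle of $Z'_J$ and the other as that of $-Z_J$. Omit the handles on the $m_j$ for the moment. The 2-handles along $\mathbf a$ and $\mathbf b$ refill the disks removed from the opposite hemispheres. So the union is $S^4$ surgered along the spheres formed by the two disks bounded by each $c_j$, $j\in J$. Adding the two handles on $m_j$ amounts to surgery on the dual circle, and since $-2p$ is even it undoes the first surgery. All of this happens away from $D'_J\cup D_J$. We are left with the union of two boundary-parallel disks in the two hemispheres, which is unknotted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Make the choices of Proposition \ref{prop:lower}, and enlarge $J$ from $\emptyset$ to $\{1,\dots,k\}$ one element at a time. By Lemma \ref{lem:step}, some $J$ has $d(P_J,P'_J)=n$. Write $P=P_J$ and $P'=P'_J$. Form the boundary sums along the knots
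\[
(B^4,D_1)=P\natural P',\qquad(B^4,D_2)=P'\natural P .
\]
They have the same boundary, and we regard both disks as lying in $W\natural B^4\cong W$.

By Lemma \ref{lem:ball}, both complements in $B^4$ have fundamental group $\Z$, generated by a meridian of the boundary knot. Conway--Powell \cite[Theorem 1.2]{CP} proved that any two such disks with the same boundary are topologically ambiently isotopic relative to the boundary. This gives (1).

Each of $P\natural P'$ and $P'\natural P$ is within distance $n$ of $P'\natural P'$. To see this, attach $W$ and stabilize in the summand that changes, and use the identity on the other summand. Composing the two diffeomorphisms gives $d(P\natural P',P'\natural P)\leq n$.

For the reverse inequality, attach $W$ to the first summand. Glue $-P$ to the second summand along the part of its boundary outside the summing ball. By Lemma \ref{lem:unknot}, this turns either second summand into a trivial disk pair, which is just a collar on the summing ball. A diffeomorphism relative to the boundary extends over $-P$ by the identity. Hence $d(P\natural P',P'\natural P)\geq d(P,P')=n$. With Lemma \ref{lem:isotopy}, this gives (2).

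Boundary sum of disk pairs is commutative, so an orientation-preserving diffeomorphism of $B^4$ takes $D_1$ to $D_2$. After an isotopy away from the disks, it is the identity near the 3-ball along which $W$ is attached. It then extends over $W$, which gives (3).
\end{proof}

\section{Representation Varieties}\label{sec:words}

In this section we prove Proposition \ref{prop:words}. That representation varieties can be made to order is familiar from the work of Kapovich--Millson \cite{KM}. We also need to control the base point bundle, and we use a direct construction. We first write down a polynomial model on the Lie algebra, and then realize it as a scaling limit of words.

\subsection{A polynomial model}
In this section we identify $\g$ with $\R^3$ so that the bracket is the cross product, and we use the Euclidean norm. For $u,v\in\g^{2k}$, put $\delta_j=v_j-v_{k+j}$ and
\begin{gather*}
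c(u,v)=\sum_{a=1}^{2k}\sum_{j=1}^k|u_a\times\delta_j|^2,\\
f(u,v)=u-L\,c(u,v)\big(1-|u|^2-|v|^2\big)\,v\ \in\g^{2k}.
\end{gather*}
Here $L$ is a positive integer. The map $f$ commutes with $SO(3)$ and with the exchange of indices $\iota$. Let
\[
\mathrm{St}=\Big\{(e_1,\dots,e_k)\in(\R^3)^k:\ \sum_je_je_j^T=\mathrm{Id}\Big\}.
\]
This is the Stiefel manifold of orthonormal 3-frames in $\R^k$, with its free $SO(3)$-action.

\begin{lemma}\label{lem:model}
Let $\cC_0$ be the zero set of $f$ in the open set $\{u\neq0,\ |u|^2+|v|^2<1\}$. For a suitable $L$, the set $\cC_0$ is compact, $c>0$ on $\cC_0$, the map $f$ is a submersion along $\cC_0$, and there is an equivariant map $\mathrm{St}\to\cC_0$.
\end{lemma}

\begin{proof}
For $\lambda\in\R$, put
\[
\Psi(\lambda,v)=\lambda\,c(v,v)\big(1-(1+\lambda^2)|v|^2\big),
\]
so that $f(\lambda v,v)=\lambda(1-L\Psi)v$. A polynomial has finitely many critical values, so we can choose $L\geq41$ such that $1/L$ is a regular value of $\Psi$. At a zero of $f$ the vector $u$ is a multiple of $v$. Hence
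\[
\cC_0=\{(\lambda v,v):\ \Psi(\lambda,v)=1/L,\ (1+\lambda^2)|v|^2\leq1\}.
\]
On this set $1/L\leq\lambda c(v,v)\leq C|u||v|^3$. So $|u|$ and $|v|$ are bounded away from zero, $\lambda$ is bounded, $\cC_0$ is compact, and $c>0$ on it.

At a point of $\cC_0$, varying $u$ shows that $df$ maps onto $\g^{2k}/\R v$. Varying $(\lambda,v)$ in the formula for $f(\lambda v,v)$ shows that its image contains $v$. So $f$ is a submersion there.

For $e\in\mathrm{St}$, let $v=\frac13(e_1,\dots,e_k,0,\dots,0)$. Then $|v|^2=1/3$ and $c(v,v)=(9-3)/81$. Thus $\Psi(\lambda,v)=\frac2{81}\lambda(2-\lambda^2)$. This equals $1/L$ for some $\lambda\in(0,1)$ independent of $e$, and $e\mapsto(\lambda v,v)$ is the required map.
\end{proof}

Call an iterated cross product of the vectors $u_a,v_a,\delta_j$ \emph{mixed} if at least one entry is a $u_a$ and at least one is a $\delta_j$.

\begin{lemma}\label{lem:lie}
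Each component of $f(u,v)-u$ is a rational linear combination of mixed products.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the rational span of the mixed products. For $\alpha,\beta\in\R^3$, the linear map $T\xi=\alpha\times(\beta\times\xi)$ has trace $-2\alpha\cdot\beta$ and transpose $T^*\xi=\beta\times(\alpha\times\xi)$. Every linear map of $\R^3$ satisfies
\[
(\operatorname{tr}T)\,\xi\times\zeta=T\xi\times\zeta+\xi\times T\zeta+T^*(\xi\times\zeta).
\]
It follows that $\mathcal J$ is closed under multiplication by $\alpha\cdot\beta$ whenever $\alpha$ and $\beta$ are variables or iterated cross products of variables. For $\xi=u_a\times\delta_j$ we get
\[
|\xi|^2v_i=(\xi\cdot v_i)\,\xi-\xi\times(\xi\times v_i)\in\mathcal J .
\]
So $c\,v_i\in\mathcal J$, and therefore also $(|u|^2+|v|^2)\,c\,v_i\in\mathcal J$.
\end{proof}

\subsection{From polynomials to words}

\begin{proof}[Proof of Proposition \ref{prop:words}]
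For $1\leq j\leq k$, write $f_j=u_j+\sum_\nu q_{j\nu}B_{j\nu}$, where $q_{j\nu}\in\mathbb Q$ and $B_{j\nu}$ is a mixed product with $d_{j\nu}\geq2$ entries. Let $\widehat B_{j\nu}$ be the iterated group commutator of the same shape, with $u_a,v_a,\delta_i$ replaced by $x_a,y_a,y_iy_{k+i}^{-1}$. For a positive integer $\ell$ divisible by all the denominators, set
\[
\mathsf w_j=\prod_\nu\big(\widehat B_{j\nu}\big)^{q_{j\nu}\ell^{\,d_{j\nu}-1}} .
\]
An iterated commutator with a trivial entry is trivial. This proves (1).

Substitute $x_a=\exp(u_a/\ell)$ and $y_a=\exp(v_a/\ell)$. By the Baker--Campbell--Hausdorff formula,
\[
\log\widehat B_{j\nu}=\ell^{-d_{j\nu}}\big(B_{j\nu}(u,v)+O(1/\ell)\big)
\]
in $C^1$ on compact sets. So the corresponding factor of $\mathsf w_j$ has logarithm $\ell^{-1}(q_{j\nu}B_{j\nu}+O(1/\ell))$. The number of factors is independent of $\ell$, and $f$ commutes with $\iota$. Therefore the equivariant maps
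\[
f^{(\ell)}(u,v)=\ell\log R\big(\exp(u/\ell),\exp(v/\ell)\big)
\]
converge to $f$ in $C^1$ on compact sets.

Choose a compact invariant neighborhood $\mathcal N$ of $\cC_0$ that contains no other zeros of $f$, and on which $c>0$ and $f$ is a submersion. For large $\ell$, every convex combination of $f$ and $f^{(\ell)}$ is a submersion on $\mathcal N$ with no zeros on its frontier. So the zero set of $f^{(\ell)}$ in $\mathcal N$ is equivariantly diffeomorphic to $\cC_0$. Let $\cC$ be its image in $G^{4k}$. It is open and closed in $R^{-1}(1)$, and $R$ is a submersion along it.

Since $c>0$, we have $u\neq0$, and the vectors $u_a,v_a$ are not all collinear. So for large $\ell$ each point of $\cC$ is irreducible and has some $x_a\neq1$. Also $|y_a-1|=O(1/\ell)$. This proves (2).

The manifold $\mathrm{St}$ is $(k-4)$-connected. Hence $H^*(BSO(3);\F)=\F[w_2,w_3]$ injects into $H^*(\mathrm{St}/SO(3);\F)$ in degrees at most $k-3$. The equivariant map $\mathrm{St}\to\cC$ factors this homomorphism through $H^*(\bC;\F)$. This proves (3).
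\end{proof}

\section{Properties of the Invariant}\label{sec:properties}

We return to the setting of Section \ref{sec:invariant}. In both propositions below, the lower bound on $p$ does not depend on the closed summand.

\subsection{A vanishing result}

\begin{proposition}\label{prop:vanish}
For large $p$ and every closed connected oriented $M'$,
\[
I\big((X'_p\#M')\cup U\big)=0 .
\]
\end{proposition}

\begin{proof}
Use a standard metric. The fixed part, with the summing ball removed, has a geometry independent of $p$ and $M'$. Its fundamental group is $\pi_1(V'\cup-V)$. Extend our loops in $V^-$ to a finite generating set of this group.

Suppose there are zeros in $\cB$ for arbitrarily large $p$, with any choices of $M'$. By \eqref{eq:energy} and Lemma \ref{lem:holonomy}, a subsequence of their holonomies converges to a representation of $\pi_1(V'\cup-V)$. Its restriction to $\pi_1V$ lies in $\cT$, and hence in $\cC$. This contradicts (c). So $\cZ$ is empty for large $p$.
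\end{proof}

\subsection{A nonvanishing result}

\begin{proposition}\label{prop:compute}
For large $p$ and every closed oriented simply connected $M$,
\[
I\big((X_p\#M)\cup U\big)=w_3(E)^{b^+(M)}\cap[\bC].
\]
\end{proposition}

Give $N=(X_p\#M)\cup U$ a standard metric, and let $N_0$ be the complement of the interiors of the necks. Since $V$ has no handles of index greater than $2$, the map $\pi_1(\partial V)\to\pi_1V$ is onto. Hence the inclusion $V^-\subset N_0$ induces an isomorphism of fundamental groups.

By Lemma \ref{lem:compact}, we may compute $I(N)$ with $\omega=\beta^+$. The equation then reads $\Xi^+=0$, where
\[
\Xi(A,\eta)=F_A-\sum_i\phi_i\,\beta .
\]
The bundle is trivial and $\beta\wedge\beta=0$. So every configuration satisfies
\[
\int_N\langle\Xi\wedge\Xi\rangle=-2\sum_i\int_{Q_i}\langle\phi_i,F_A\rangle\wedge\beta .
\]
The forms $F_A$ and $\Xi$ have the same restriction to each fiber. Take $p$ so large that $24\pi\tau/p\leq1/2$. Then Lemma \ref{lem:fiber} gives, for \emph{every} configuration with $p|\eta|<\tau$,
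\begin{equation}\label{eq:key}
\Big|\int_N\langle\Xi\wedge\Xi\rangle\Big|\leq\frac12\,\|\Xi\|^2_{L^2(\bigcup Q_i)} .
\end{equation}
This inequality determines both the zero set and the linearization.

\begin{lemma}\label{lem:zeros}
The map $\Phi$ restricts to a homeomorphism $\cZ\to\bC$.
\end{lemma}

\begin{proof}
Put a solution in Coulomb gauge relative to a nearby smooth connection. If $A$ is of class $C^{j,1/3}$, then so is $\phi_i\beta$, and so $A$ is of class $C^{j+1,1/3}$. Thus $A$ is smooth. Since $\Xi$ is anti-self-dual, the left side of \eqref{eq:key} equals $\|\Xi\|^2$. Hence $\Xi=0$. In particular $A$ is flat on $N_0$, and its holonomy lies in $\cC$.

On $Q_i$ we have $F_A=\phi_i\beta$, so $A$ is flat on the fibers. Trivialize the bundle by transport radially along the graph of $\psi$ and then along the fibers. In this gauge $\phi_i$ is the constant $\eta_i$, and the connection form vanishes on vertical vectors. The mixed components of the curvature vanish, so the form is pulled back from $\Delta$, where it is in radial gauge. Therefore
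\[
A=\eta_i\,\alpha\quad\text{on }Q_i,
\]
where $\alpha$ is the rotation invariant primitive of $\beta$ that is a multiple of $d\theta$. Conversely, this model solves the equation on $Q_i$ for any $\eta_i$. It is flat near $\partial Q_i$, with holonomy $\exp(-\mu\eta_i)$ around $\partial\Delta$.

We have $\mu|\eta_i|\leq6\pi\tau<\pi$, so this holonomy determines $\eta_i$. It follows that a flat connection on $N_0$ extends to at most one point of $\cZ$. If its holonomy lies in $\cC$, then by (b) we can solve for $\eta_i$ with $\mu|\eta_i|\leq\pi t/2$ and glue in the models. This gives $p|\eta|\leq\sqrt r\,t/4<\tau$, so the extension lies in $\cZ$. Thus $\Phi|_{\cZ}$ is a continuous bijection, and $\cZ$ is compact.
\end{proof}

Let $b=b^+(M)$. Choose a $b$-dimensional space $\mathcal H$ of closed real 2-forms, supported in the punctured summand $M$, on which the wedge pairing is positive definite. At a zero $(A,\eta)$ the connection is flat on this simply connected region. Transport along a fixed path in $N_0$ identifies the parallel sections of the adjoint bundle there with the fiber of $E$. We can therefore view elements of $\mathcal H\otimes E$ as $d_A$-closed 2-forms on $N$. Write
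\[
\dot\Xi=d_Aa-\sum_i\dot\phi_i\,\beta
\]
for the derivative of $\Xi$ at $(A,\eta)$ in the direction $(a,\dot\eta)$.

\begin{lemma}\label{lem:linear}
Suppose that $\dot\Xi^+=\zeta^+$ for some $\zeta\in\mathcal H\otimes E$.
\begin{enumerate}
\item Then $\zeta=0$ and $\dot\Xi=0$.
\item If also $d\Phi(a,\dot\eta)=0$, then $(a,\dot\eta)$ is tangent to the gauge orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{eq:key} to $(A+\epsilon a,\eta+\epsilon\dot\eta)$, divide by $\epsilon^2$, and let $\epsilon\to0$. Since $\Xi(A,\eta)=0$, this shows that \eqref{eq:key} holds with $\dot\Xi$ in place of $\Xi$. The form $\zeta$ is $d_A$-closed and vanishes on the necks, so $\int\langle\dot\Xi\wedge\zeta\rangle=0$. The form $\dot\Xi-\zeta$ is anti-self-dual and equals $\dot\Xi$ on the necks. Hence
\[
\|\dot\Xi-\zeta\|^2+\int_N\langle\zeta\wedge\zeta\rangle=-\int_N\langle\dot\Xi\wedge\dot\Xi\rangle\leq\frac12\|\dot\Xi-\zeta\|^2 .
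\]
The pairing is positive definite on $\mathcal H\otimes E$, so $\zeta=0$ and $\dot\Xi=0$.

(2) We may change $(a,\dot\eta)$ by infinitesimal gauge transformations. In Coulomb gauge $a$ is smooth, as in Lemma \ref{lem:zeros}. By (1), $a$ is $d_A$-closed on $N_0$. Its class in $H^1(N_0;\ad\rho)=H^1(V;\ad\rho)$ is $d\Phi(a,\dot\eta)=0$. So we may assume that $a$ is smooth and vanishes on $N_0$.

On $Q_i$, use the gauge $A=\eta_i\alpha$ and fix a point $q\in\partial\Delta\times\{o\}$. The equation $d_Aa=\dot\phi_i\beta$ shows that $a$ is closed on each fiber. Integrate $a$ radially along the graph of $\psi$ and then along the fibers. This gives a smooth section $\xi$ such that $a'=a-d_A\xi$ vanishes along all of these paths. We choose the constant of integration so that $\xi(q)=0$. Let $(a',\kappa)$ be the result of subtracting the infinitesimal gauge transformation $\xi$ from $(a,\dot\eta_i)$.

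Both $A$ and $a'$ vanish along the paths defining $\phi_i$. So the equation becomes $d_Aa'=\kappa\beta$. Its mixed components show that $a'$ is pulled back from $\Delta$, where it has no radial component. Hence $a'=\kappa\alpha$.

Since $a$ vanishes on $\partial Q_i$ and $\xi(q)=0$, the holonomy at $q$ around $\partial\Delta\times\{o\}$ has zero derivative in the direction $a'$. The exponential map is a local diffeomorphism at $-\mu\eta_i$, so $\kappa=0$. Thus on $Q_i$ the vector $(a,\dot\eta_i)$ is the infinitesimal action of $\xi$. The section $\xi$ is parallel on $\partial Q_i$ and vanishes at $q$, so it vanishes on $\partial Q_i$. Doing this on each neck and extending by zero over $N_0$ proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compute}]
We have $\chi(N)=2\chi(V)+2r+\chi(M)-2$ and $\sigma(N)=\sigma(M)$. By \eqref{eq:index}, the index is
\[
-3\chi(V)-3b=\dim\bC-3b .
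\]
By Lemma \ref{lem:linear}, at every zero $\mathcal H\otimes E$ injects into the cokernel of the linearization, and $d\Phi$ is injective on the kernel. So the cokernel has dimension at least $3b$, and the kernel has dimension at most $\dim\bC$. The index forces equality in both. Thus the cokernel is $\mathcal H\otimes E$, and $d\Phi$ maps the kernel isomorphically onto the tangent space of $\bC$.

By the implicit function theorem, near each of its points $\cZ$ lies in a finite-dimensional submanifold tangent to the kernel. The map $\Phi$ is a local diffeomorphism on this submanifold. By Lemma \ref{lem:zeros}, $\cZ$ fills it near the point. So $\cZ$ is a submanifold whose tangent spaces are the kernels, $\Phi:\cZ\to\bC$ is a diffeomorphism, and the cokernel bundle is $E^{\oplus b}$. The top Stiefel--Whitney class of this bundle is $w_3(E)^b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
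Take $t$ from Proposition \ref{prop:apriori}, and take $p$ large enough for all the results above. Suppose that a diffeomorphism $X_p\#M\to X'_p\#M'$ is the identity on the boundary. After an isotopy in a collar, it extends by the identity over $U$. So the two closures have the same invariant. By Propositions \ref{prop:vanish} and \ref{prop:compute}, we get $w_3(E)^{b^+(M)}\cap[\bC]=0$. Poincar\'e duality on the closed manifold $\bC$ then gives $w_3(E)^{b^+(M)}=0$, contrary to the hypothesis.
\end{proof}

\end{document}
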